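\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Unitary representations of hyperbolic reflection groups]{Approximating and lifting unitary representations of hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\eps}{\varepsilon}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\sm}{\smallsetminus}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{question}{Question}

\begin{document}

\begin{abstract}
  We prove that the full $C^*$-algebra of every Gromov-hyperbolic right-angled Coxeter group is residually finite-dimensional and has the lifting property. This applies to some uniform lattices in $\PO(4,1)$, and to hyperbolic groups of arbitrarily large cohomological dimension. We also determine the right-angled Artin groups whose full $C^*$-algebra is residually finite-dimensional: they are those whose graph has no induced square. The proofs use a construction on unitary representations which resembles the gluing of Coxeter polyhedra along a line.
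\end{abstract}

\maketitle

A countable group $\Gamma$ is called {\em residually finite-dimensional} (RFD) if the norm of every $x \in \CC\Gamma$ in the full $C^*$-algebra $C^*(\Gamma)$ is the supremum of $\|\rho(x)\|$ over the finite-dimensional unitary representations $\rho$. For finitely generated groups this is much stronger than residual finiteness, since all unitary representations must be approximated. A companion notion is the {\em lifting property} (LP), which asks that every unital completely positive (ucp) map from $C^*(\Gamma)$ to a quotient $C^*$-algebra $B/I$ come from a ucp map to $B$.

Free groups have both properties, by theorems of Choi \cite{Choi} and Kirchberg \cite{Kir94}. The groups $\mathrm{SL}_n(\ZZ)$, $n \ge 3$, have neither \cite{Bekka,ISW}. Deciding what happens in between can be hard even for very simple presentations. The statement that $\FF_2 \times \FF_2$ is RFD is equivalent to a positive answer to Connes' embedding problem (see \cite{Kir93} and \cite[Proposition 3.19]{Oza04}), so it is false by \cite{MIP}. The purpose of this paper is to prove both properties for all right-angled Coxeter and Artin groups whose graph has no induced square.

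We fix some notation. Let $L$ be a finite simple graph with vertex set $S$, and write $u \sim v$ for adjacency. Given $m_v \in \{2, 3, \ldots, \infty\}$ for $v \in S$, let
\[
\Gamma_{L,m} = \left\langle g_v,\ v \in S \ \middle|\ g_v^{m_v} \text{ if } m_v < \infty,\ [g_u, g_v] \text{ if } u \sim v \right\rangle.
\]
This is the right-angled Coxeter group $W_L$ if all $m_v = 2$, and the right-angled Artin group $A_L$ if all $m_v = \infty$. We say that $L$ has {\em no squares} if each of its cycles of length 4 has a diagonal.


\subsection*{Hyperbolic reflection groups}

Lubotzky and Shalom \cite{LuSh} proved that surface groups and some lattices in $\PO(3,1)$ are RFD, and even that representations with finite image suffice (property FD). Fournier-Facio and Willett \cite{FFW} recently obtained FD and the local form of LP for 3-manifold groups and limit groups, among others. For lattices in dimension 3 the known route goes through fibrations over the circle, which do not exist in dimension 4. To my knowledge, neither RFD nor the local lifting property was known for any lattice in $\PO(d,1)$ with $d \ge 4$.

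\begin{theo} \label{main1}
  Every Gromov-hyperbolic right-angled Coxeter group is RFD and has LP.
\end{theo}

Both properties pass to subgroups and to finite-index overgroups (Lemma \ref{permanence}). So they hold for every lattice in $\PO(4,1)$ commensurable with the reflection group of a compact right-angled polyhedron, such as the 120-cell. They also hold for the hyperbolic Coxeter groups of arbitrarily large virtual cohomological dimension constructed in \cite{JS03}.

There are no compact right-angled polyhedra in $\HH^d$ for $d \ge 5$, and the representations we construct have no reason to have finite image. We therefore leave the following open.

\begin{question}
  Is every cubulated hyperbolic group RFD, and does it have LP? Do the groups in Theorem \ref{main1} have property FD?
\end{question}


\subsection*{Right-angled Artin groups}

Since $\FF_2 \times \FF_2$ is the Artin group of the square, \cite{MIP} raises the problem of deciding which right-angled Artin groups are RFD. Some positive cases are given in \cite{FFW}. As far as I know they are confined to chordal graphs, whose groups are iterated amalgams over abelian subgroups, and the case of the pentagon was open. We give a complete answer.

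\begin{theo} \label{main2}
  The group $A_L$ is RFD if and only if $L$ has no squares. In this case it also has LP.
\end{theo}

The ``only if'' part is a direct consequence of \cite{MIP}, and the new statements are the other two. By a result of Fritz--Netzer--Thom \cite{FNT} on finitely presented RFD groups, it follows that the $C^*(\Gamma)$-norm of an element of $\ZZ\Gamma$ is computable when $\Gamma$ is $W_L$ or $A_L$ and $L$ has no squares. The lifting property extends to graph products of arbitrary countable amenable groups over these graphs (Proposition \ref{amenable}).


\subsection*{Almost commuting unitaries}

The same construction gives a dimension-free stability statement in operator norm.

\begin{theo} \label{main3}
  Suppose that $L$ has no squares and let $\Gamma = \Gamma_{L,m}$. For every $\eps > 0$ there are $\delta > 0$ and $k \ge 1$ with the following property. Let $U_v$, $v \in S$, be unitaries on a Hilbert space $H$, with $U_v^{m_v} = 1$ if $m_v < \infty$ and $\|U_uU_v - U_vU_u\| \le \delta$ if $u \sim v$. Then there are a unitary representation $\rho$ of $\Gamma$ on $H^k$ and an isometry $V : H \to H^k$ such that
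  \[
  \|\rho(g_v)V - VU_v\| \le \eps \quad \text{for all } v \in S.
  \]
  For $\Gamma = W_L$ one can take for $k$ the number of cliques of $L$, counting the empty one, whatever the value of $\eps$.
\end{theo}


\subsection*{Gluing along a line}

Our scheme resembles Raimbault's construction of invariant random subgroups in reflection groups \cite{Rai}, itself a variant of one in \cite{7s}. There, Coxeter polyhedra are strung along a line. The only conditions to check concern dihedral angles, so the block may change freely along the chain. Moreover a finite stretch of the chain, with its ends declared to be mirrors, gives a subgroup of finite index (this use of mirrors goes back to Scott \cite{Scott}).

A unitary representation of $W_L$ is a family of projections $p_v = (1-g_v)/2$ whose ranges, the ``faces'', meet at right angles along the edges of $L$. Our blocks are the families $(tp_v)$, which go from the given representation at $t = 1$ to the case where every face is a mirror at $t = 0$. We cut the Hilbert space into a line of finite-dimensional layers and put one block on each, with $t$ decreasing slowly to $0$. Unlike polyhedra, these blocks do not fit exactly, and the resulting angles are only almost right. The main new step is to correct them (Lemma \ref{criterion} and Proposition \ref{correction}). When $L$ has no squares, the equations for right angles form a triangular system in the entries of a suitable Gram matrix, so they can be solved exactly.

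Several other ingredients have known antecedents. Slow interpolation along a line of layers is a classical device, used in Voiculescu's theorem on quasidiagonality \cite{Voi}. It was applied to homogeneous relations by Loring--Shulman \cite{LoSh}, and Ozawa \cite{Oza13} showed that almost commuting matrices suffice to approximate commuting operators in Tsirelson's problem. The Gram matrix of a block is a restriction of the positive kernel of Bo\.zejko--Speicher \cite{BS}. Our right-angle condition resembles the conditional independence defining Pickard's random fields \cite{Pickard}. The link between LP and the lifting of dilations is developed by Enders--Shulman \cite{ES}.


\subsection*{Organisation}

Section \ref{sec:polyhedra} introduces the Gram matrices and shows how to correct angles. In Section \ref{sec:groups} we turn them into representations of $\Gamma_{L,m}$ and prove Theorem \ref{main3}. The chains of blocks are built in Section \ref{sec:chains}, which gives RFD. Section \ref{sec:lifting} deals with LP and completes the proofs of Theorems \ref{main1} and \ref{main2}.


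\section{Right-angled polyhedra over a $C^*$-algebra} \label{sec:polyhedra}

In this section $L$ is a finite graph with no squares. We denote by $\cK$ the set of its cliques, including the empty one, and abbreviate $\sigma \cup \{u\}$ to $\sigma u$. We let $B$ be a unital $C^*$-algebra, represented faithfully and unitally on a Hilbert space $H$. For operators, $[x,y]$ means $xy - yx$.

\subsection{Construction}

Let $G = (G_{\tau,\tau'}) \in M_\cK(B)$ be positive and invertible. Let $J_\tau : H \to H^\cK$ be the column of $G^{1/2}$ with index $\tau$, so that $J_\tau^*J_{\tau'} = G_{\tau,\tau'}$. Then $H^\cK$ is the topological direct sum of the subspaces $N_\tau = J_\tau H$. The {\em face} associated with a clique $\sigma$ is the closed subspace
\[
E_\sigma = \bigoplus_{\tau \supseteq \sigma} N_\tau.
\]
If $\alpha \cup \beta$ is a clique then $E_\alpha \cap E_\beta = E_{\alpha \cup \beta}$.

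Let $G[\sigma]$ be the principal submatrix of $G$ indexed by the cliques containing $\sigma$. It is positive and invertible, and the orthogonal projection onto $E_\sigma$ is
\begin{equation} \label{projection}
  P_\sigma = \sum_{\alpha, \beta \supseteq \sigma} J_\alpha \, (G[\sigma]^{-1})_{\alpha,\beta} \, J_\beta^* \ \in M_\cK(B).
\end{equation}
We call $G$ {\em right-angled} if $P_uP_w = P_{uw}$ whenever $u \sim w$. Taking adjoints shows that $P_u$ and $P_w$ then commute. A product of commuting projections is the projection onto the intersection of their ranges, so in this case $P_\sigma = \prod_{v \in \sigma} P_v$ for every clique $\sigma$.


\subsection{A criterion for right angles}

Say that two cliques $\tau, \tau'$ are {\em tied} if some $u \in \tau \sm \tau'$ is adjacent to some $w \in \tau' \sm \tau$. For each unordered tied pair we choose one such edge $uw$, once and for all, and put
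\[
\gamma(\tau, \tau') = \gamma(\tau', \tau) = (\tau \cap \tau') \cup \{u, w\}.
\]
This is a clique. Writing $\gamma$ for it, we consider the equation
\begin{equation} \label{tie}
  G_{\tau,\tau'} = \sum_{\alpha, \beta \supseteq \gamma} G_{\tau,\alpha} \, (G[\gamma]^{-1})_{\alpha,\beta} \, G_{\beta,\tau'}.
\end{equation}
By \eqref{projection} it says that $\langle x, y\rangle = \langle x, P_\gamma y\rangle$ for all $x \in N_\tau$ and $y \in N_{\tau'}$. The next lemma is the only place where the absence of squares is needed.

\begin{lem} \label{criterion}
  A positive invertible $G \in M_\cK(B)$ is right-angled if and only if \eqref{tie} holds for every tied pair.
\end{lem}

\begin{proof}
  Suppose that $G$ is right-angled. Let $\tau, \tau'$ be tied, with chosen edge $uw$, and let $\sigma = \tau \cap \tau'$. We have $N_\tau \subseteq E_{\sigma u}$, $N_{\tau'} \subseteq E_{\sigma w}$ and $P_{\sigma u}P_{\sigma w} = P_{\sigma uw}$, which gives \eqref{tie}.

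  For the converse we prove the following by descending induction on $r$:
  \begin{equation} \label{induction}
    P_\alpha P_\beta = P_{\alpha \cup \beta} \quad \text{whenever } \alpha \cup \beta \in \cK \text{ and } |\alpha \cap \beta| \ge r.
  \end{equation}
  This is vacuous for large $r$, and the case $r = 0$ implies the lemma. Assume it for $r+1$. It suffices to show that
  \begin{equation} \label{step}
    P_{\sigma u}P_{\sigma w} = P_{\sigma uw}
  \end{equation}
  whenever $|\sigma| = r$ and $\sigma uw$ is a clique with $r+2$ vertices. Indeed, let $\alpha \cup \beta$ be a clique with $\alpha \cap \beta = \sigma$. By \eqref{step} the projections $P_\sigma$ and $P_{\sigma v}$, $v \in (\alpha \cup \beta) \sm \sigma$, commute pairwise. Hence $P_\alpha = P_\sigma\prod_{v \in \alpha \sm \sigma} P_{\sigma v}$, and likewise for $\beta$ and $\alpha \cup \beta$, which gives \eqref{induction}.

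  As $E_{\sigma uw}$ lies in both $E_{\sigma u}$ and $E_{\sigma w}$, the equality \eqref{step} amounts to
  \begin{equation} \label{goal}
    \langle x, y \rangle = \langle x, P_{\sigma uw} y\rangle
  \end{equation}
  for all $x \in N_\tau$, $y \in N_{\tau'}$ with $\tau \supseteq \sigma u$ and $\tau' \supseteq \sigma w$. If $w \in \tau$ or $u \in \tau'$ then $x$ or $y$ belongs to $E_{\sigma uw}$ and this is clear. So we assume $u \in \tau \sm \tau'$ and $w \in \tau' \sm \tau$.

  \medskip

  Suppose first that $\tau \cap \tau'$ contains a vertex $v \notin \sigma$. Then $\sigma uwv$ is a clique, $x \in E_{\sigma uv}$ and $y \in E_{\sigma wv}$. The induction hypothesis applies to the pairs $(\sigma uv, \sigma wv)$ and $(\sigma uw, \sigma wv)$, and gives
  \[
  P_{\sigma uv}\, y = P_{\sigma uwv}\, y = P_{\sigma uw}\, y.
  \]
  Since $\langle x, y\rangle = \langle x, P_{\sigma uv}y\rangle$ we obtain \eqref{goal}.

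  \medskip

  Suppose now that $\tau \cap \tau' = \sigma$. For each edge $u_1w_1$ with $u_1 \in \tau \sm \sigma$ and $w_1 \in \tau' \sm \sigma$ put
  \[
  \phi(u_1, w_1) = \langle x, P_{\sigma u_1w_1} y\rangle.
  \]
  By \eqref{tie}, $\phi$ takes the value $\langle x, y\rangle$ on the chosen edge. So we only have to show that $\phi$ is constant.

  Consider two distinct such edges $u_1w_1$ and $u_1w_2$. Then $\sigma u_1w_1w_2$ is a clique and $y \in E_{\sigma w_1w_2}$. The induction hypothesis for the pairs $(\sigma u_1w_i, \sigma w_1w_2)$ gives
  \[
  P_{\sigma u_1w_1}\, y = P_{\sigma u_1w_1w_2}\, y = P_{\sigma u_1w_2}\, y,
  \]
  so $\phi(u_1, w_1) = \phi(u_1, w_2)$. The same argument applied to $x$ shows that $\phi$ agrees on two edges with a common endpoint in $\tau'$. Finally, let $u_1w_1$ and $u_2w_2$ be disjoint. Since $\tau$ and $\tau'$ are cliques, $u_1, w_1, w_2, u_2$ is a cycle of length 4. It has a diagonal, which is $u_1w_2$ or $u_2w_1$. This diagonal is an edge on which $\phi$ is defined, and it shares an endpoint with each of the two given edges. Hence $\phi(u_1, w_1) = \phi(u_2, w_2)$.
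\end{proof}


\subsection{Blocks}

Let $0 < t < 1$. A {\em $t$-family} for $L$ in $B$ is a tuple $a = (a_v)_{v \in S}$ of elements of $B$ with $0 \le a_v \le t$. Its {\em defect} is the maximum of $\|[a_u, a_v]\|$ over the edges of $L$ (zero if there are none). Put $c_v = a_v^{1/2}$. We fix an order on $S$, and for a clique $\sigma$ we write $a_\sigma$ and $c_\sigma$ for the products over $v \in \sigma$ in increasing order, the empty product being 1. Define a self-adjoint matrix $M(a) \in M_\cK(B)$ by
\[
M(a)_{\tau,\tau'} = c_{\tau \sm \tau'}^*\, c_{\tau' \sm \tau}.
\]

\begin{lem} \label{block}
  If $a$ has defect zero then $M = M(a)$ is positive, invertible and right-angled, and $J_\emptyset^* P_\sigma J_\emptyset = a_\sigma$ for every clique $\sigma$.
\end{lem}

\begin{proof}
  Products over a clique now do not depend on the order, and are self-adjoint. Put $d_\sigma = \prod_{v \in \sigma}(1 - a_v)^{1/2}$. Define $T_{\sigma,\tau} = d_\sigma c_{\tau \sm \sigma}$ if $\sigma \subseteq \tau$, and $T_{\sigma,\tau} = 0$ otherwise. The matrix $T$ is triangular, and its diagonal entries are invertible because $t < 1$. So $T$ is invertible. With $\kappa = \tau \cap \tau'$ we have
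  \[
  (T^*T)_{\tau,\tau'} = c_{\tau \sm \tau'} \Big( \sum_{\sigma \subseteq \kappa} d_\sigma^2\, a_{\kappa \sm \sigma} \Big) c_{\tau' \sm \tau} = M_{\tau,\tau'},
  \]
  since the sum is the expansion of $\prod_{v \in \kappa}((1 - a_v) + a_v) = 1$. Thus $M$ is positive and invertible.

  Let $u$ be a vertex and $\kappa$ any clique not containing it. Let $\kappa_1$ be the set of neighbours of $u$ in $\kappa$, let $\kappa_2 = \kappa \sm \kappa_1$, and let $\kappa'$ be the clique $\kappa_1 \cup \{u\}$. A clique $\tau$ containing $u$ is disjoint from $\kappa_2$, and $c_u$ commutes with $c_{\kappa_1 \sm \tau}$, so
  \[
  M_{\tau,\kappa} = c_{\tau \sm \kappa'}\, c_u\, c_{\kappa_1 \sm \tau}\, c_{\kappa_2} = M_{\tau,\kappa'}\, c_u c_{\kappa_2}.
  \]
  This means that the range of $J_\kappa - J_{\kappa'}c_uc_{\kappa_2}$ is orthogonal to $E_u$. Hence $P_uN_\kappa \subseteq N_{\kappa'}$. If $w \in \kappa$ is adjacent to $u$ then $N_{\kappa'} \subseteq E_{uw}$. The summands of $E_w$ indexed by cliques containing $u$ already lie in $E_{uw}$. So $P_uE_w \subseteq E_{uw}$, and $P_uP_w = P_{uw}P_uP_w = P_{uw}$.

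  Finally, for $\tau \supseteq \sigma$ we have $M_{\tau,\emptyset} = c_\tau = M_{\tau,\sigma}c_\sigma$. Hence $P_\sigma J_\emptyset = J_\sigma c_\sigma$, and $J_\emptyset^*P_\sigma J_\emptyset = M_{\emptyset,\sigma}c_\sigma = a_\sigma$.
\end{proof}


\subsection{Correcting the angles}

A column $V \in M_{k,1}(B)$ is called an isometry if $V^*V = 1$.

\begin{prop} \label{correction}
  Let $k = |\cK|$, $0 < t < 1$ and $\eps > 0$. There is $\delta > 0$, depending only on $L$, $t$ and $\eps$, with the following property. For every $t$-family $a$ of defect at most $\delta$ in a unital $C^*$-algebra $B$, there are projections $P_v \in M_k(B)$ and an isometry $V \in M_{k,1}(B)$ such that $[P_u, P_v] = 0$ for $u \sim v$ and
  \[
  \Big\| V^* \Big( \prod_{v \in \sigma} P_v \Big) V - a_\sigma \Big\| \le \eps \quad \text{for all } \sigma \in \cK.
  \]
\end{prop}

\begin{proof}
  Call $|\tau \cap \tau'|$ the {\em depth} of the entry $(\tau, \tau')$. Every entry of $G$ used on the right-hand side of \eqref{tie} is deeper than the one on the left. Indeed, with $\sigma = \tau \cap \tau'$ and $\gamma = \sigma uw$, we have $\tau \cap \alpha \supseteq \sigma u$, $\alpha \cap \beta \supse􏰀q \gamma$ and $\beta \cap \tau' \supseteq \sigma w$.

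  We can therefore try to define a matrix $G(a)$ by descending induction on depth. If $\tau, \tau'$ are not tied we put $G(a)_{\tau,\tau'} = M(a)_{\tau,\tau'}$, and otherwise we use \eqref{tie}. This is possible as long as the submatrices $G[\gamma]$ that we meet are invertible. The result is self-adjoint, because $\gamma(\tau,\tau')$ is symmetric.

  Call $a$ {\em admissible} if the procedure can be completed and $G(a)$ is positive and invertible. Then $G(a)$ is right-angled by Lemma \ref{criterion}. We take for $P_v$ its face projections and put $V = J_\emptyset$, which is an isometry as $G(a)_{\emptyset,\emptyset} = 1$. By Lemmas \ref{criterion} and \ref{block}, a family of defect zero is admissible and has $G(a) = M(a)$.

  It remains to show that for small enough defect $a$ is admissible and satisfies the estimate. If not, there are counterexamples $a^n$, in algebras $B_n$, with defects tending to $0$. They define a $t$-family $a$ of defect zero in $\prod_n B_n / \bigoplus_n B_n$. By Lemma \ref{block} we have $M(a) \ge \eta$ for some $\eta > 0$, and the same bound holds for each $M(a)[\gamma]$.

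  If a bounded sequence of self-adjoint matrices represents an element which is $\ge \eta$ in the quotient, then its terms are eventually $\ge \eta/2$. Their inverses are then bounded and represent the inverse. Descending induction on depth now shows that each entry of $G(a^n)$ is defined for large $n$, is bounded in $n$, and represents the corresponding entry of $G(a) = M(a)$. So $G(a^n) \ge \eta/2$ for large $n$, and $a^n$ is admissible. Moreover, by \eqref{projection} the element $V^*P_\sigma V$ attached to $a^n$ equals
  \[
  \sum_{\alpha,\beta \supseteq \sigma} G(a^n)_{\emptyset,\alpha}\, (G(a^n)[\sigma]^{-1})_{\alpha,\beta}\, G(a^n)_{\beta,\emptyset}.
  \]
  By Lemma \ref{block} this sequence represents $a_\sigma$. Its distance to $a^n_\sigma$ therefore tends to $0$, which is a contradiction.
\end{proof}


\section{From polyhedra to representations} \label{sec:groups}

From now on $\Gamma = \Gamma_{L,m}$, where $L$ has no squares. Let $\Lambda_v$ be the group of $m_v$-th roots of unity, or the whole unit circle if $m_v = \infty$.

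\subsection{Construction} \label{encoding}

Fix $0 < \eps < 1$. We encode each generator by a clique of projections. Choose $n$ and, for each $v$, points $z_{v,1}, \ldots, z_{v,n} \in \Lambda_v$ such that every point of $\Lambda_v$ is within $\eps/2$ of one of them. Choose continuous functions $f_{v,i} : \Lambda_v \to [0, 1-\eps]$ which equal $1 - \eps$ within distance $\eps/2$ of $z_{v,i}$ and vanish at distance $\ge \eps$ from it. Put
\[
F_v(x_1, \ldots, x_n) = \prod_{j=1}^n (1 - x_j) + \sum_{i=1}^n z_{v,i}\, x_i \prod_{j<i} (1 - x_j).
\]
This polynomial has degree at most one in each variable, and it maps $\{0,1\}^n$ into $\Lambda_v$. At a point of $[0,1]^n$ the formula is a convex combination of $1$ and the $z_{v,i}$. When $x_i = f_{v,i}(z)$, the first term has weight at most $\eps$, and each $z_{v,i}$ with nonzero weight is within $\eps$ of $z$. Thus
\begin{equation} \label{decode}
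  |F_v(f_{v,1}(z), \ldots, f_{v,n}(z)) - z| \le 3\eps \quad \text{for all } z \in \Lambda_v.
\end{equation}
For $\Gamma = W_L$ we make a simpler choice with the same properties: $n = 1$, $F_v(x) = 1 - 2x$ and $f_{v,1}(z) = (1-\eps)(1-z)/2$.

Let $L'$ be the graph on $S \times \{1, \ldots, n\}$ in which two distinct vertices $(u,i)$ and $(v,j)$ are adjacent if $u = v$ or $u \sim v$. It has no squares. Indeed, vertices over the same $v$ have the same closed neighbourhood, so an induced 4-cycle cannot contain two of them. It would thus project to an induced 4-cycle of $L$.

Let $k$ be the number of cliques of $L'$. For a family $b = (b_{v,i})$ we define $F_v(b)$ by expanding $F_v$ into monomials and substituting $b_{v,i}$ for $x_i$, in increasing order of $i$.

\begin{lem} \label{representation}
  There is $\delta = \delta(L, m, \eps) > 0$ with the following property. For every $(1-\eps)$-family $b$ for $L'$ of defect at most $\delta$ in a unital $C^*$-algebra $B$, there are a homomorphism $\rho$ from $\Gamma$ to the unitary group of $M_k(B)$ and an isometry $V \in M_{k,1}(B)$ such that
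  \[
  \|V^*\rho(g_v)V - F_v(b)\| \le \eps \quad \text{for all } v \in S.
  \]
\end{lem}

\begin{proof}
  Let $C$ bound the sum of the absolute values of the coefficients of each $F_v$. Apply Proposition \ref{correction} to $L'$, ordered lexicographically, with $t = 1 - \eps$ and precision $\eps/C$. Put $\rho(g_v) = F_v(P_{v,1}, \ldots, P_{v,n})$. These $n$ projections commute, so $\rho(g_v)$ is normal with spectrum in $\Lambda_v$. If $u \sim v$ then each $P_{u,i}$ commutes with each $P_{v,j}$. So all relations of $\Gamma$ hold, and the estimate follows monomial by monomial.
\end{proof}

We will also use the following remark. If $X$, $U$ are unitaries and $V$ is an isometry then $(XV - VU)^*(XV - VU) = 2 - 2\operatorname{Re}(U^*V^*XV)$, so that
\begin{equation} \label{intertwine}
  \|XV - VU\|^2 \le 2\,\|V^*XV - U\|.
\end{equation}


\subsection{Proof of Theorem \ref{main3}}

Put $b_{v,i} = f_{v,i}(U_v)$. Each $f_{v,i}$ is a uniform limit of Laurent polynomials. So the defect of $b$ tends to $0$ with $\max_{u \sim v}\|[U_u,U_v]\|$, uniformly in $H$ and the $U_v$. Once it is small enough, Lemma \ref{representation} with $B = B(H)$ and \eqref{decode} give $\|V^*\rho(g_v)V - U_v\| \le 4\eps$. By \eqref{intertwine} we get $\|\rho(g_v)V - VU_v\| \le \sqrt{8\eps}$, which suffices since $\eps$ is arbitrary. For $W_L$ we have $L' = L$, which gives the stated value of $k$. \qed


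\section{Chains of blocks} \label{sec:chains}

In this section we prove the following.

\begin{prop} \label{rfd}
  If $L$ has no squares then $\Gamma_{L,m}$ is RFD.
\end{prop}

We first record that scaling a family by a slowly varying operator produces a small defect.

\begin{lem} \label{slow}
  Let $a$ be a $t$-family for some graph and let $0 \le h \le 1$. Suppose that $\|[h, a_v]\| \le \eta$ for all vertices and $\|h[a_u, a_v]\| \le \eta$ for all edges. Then $(ha_vh)$ is a $t$-family of defect at most $5\eta$.
\end{lem}

\begin{proof}
  The product $ha_uh^2a_vh$ is within $2\eta$ of $h^3a_ua_vh$. So the commutator of $ha_uh$ and $ha_vh$ is within $4\eta$ of $h^3[a_u,a_v]h$.
\end{proof}


\subsection{Construction}

Let $\pi$ be a unitary representation of $\Gamma$ on a Hilbert space $H$. Fix a unit vector $\xi \in H$, an integer $R \ge 1$ and $0 < \eps < 1$. We use the notation of \ref{encoding}, and $\delta$ is given by Lemma \ref{representation}. The operators $a_{v,i} = f_{v,i}(\pi(g_v))$ form a $(1-\eps)$-family of defect zero for $L'$.

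Writing $|g|$ for the word length in the $g_v$, define finite-dimensional spaces
\[
K_0 = \operatorname{span}\{\pi(g)\xi :\: |g| \le R\}, \qquad K_{j+1} = K_j + \sum_{v,i} a_{v,i}K_j.
\]
The {\em layers} are $H_0 = K_0$ and $H_j = K_j \ominus K_{j-1}$ for $j \ge 1$. As $a_{v,i}$ is self-adjoint, it maps $H_j$ into $H_{j-1} \oplus H_j \oplus H_{j+1}$ (with $H_{-1} = 0$). It also preserves the orthogonal complement of the sum of all layers.

Choose an integer $N \ge 10/\delta$. Put $\theta_j = 1$ for $j \le n$, and $\theta_j = \max(0, 1 - \frac{j-n}N)$ for $j \ge n$. Let $h$ act as $\theta_j$ on $H_j$ and as $0$ on the orthogonal complement of the layers. Our chain is the family
\[
b_{v,i} = h\, a_{v,i}\, h.
\]
The range of $h$ lies in $K = K_{n+N}$, so we may view $b$ as a family of operators on the finite-dimensional space $K$.


\subsection{Verification}

The commutator $[h, a_{v,i}]$ is the sum of two operators, one mapping each layer to the next and one mapping each layer to the previous one. Each has norm at most $1/N$. By Lemma \ref{slow} the defect of $b$ is at most $10/N \le \delta$. So Lemma \ref{representation} gives a unitary representation $\rho$ of $\Gamma$ on the finite-dimensional space $K^k$, and an isometry $V : K \to K^k$.

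Since $h$ is the identity on $K_n$, a product of at most $n$ of the $b_{v,i}$ agrees on $K_0$ with the corresponding product of the $a_{v,i}$. Hence $F_v(b) = F_v(a)$ on $K_0$. With \eqref{decode} we get, for every unit vector $\zeta \in K_0$,
\[
\|V^*\rho(g_v)V\zeta - \pi(g_v)\zeta\| \le 4\eps.
\]
If $\zeta' = \pi(g_v)\zeta$ also lies in $K_0$, it follows that
\[
\|\rho(g_v)V\zeta - V\zeta'\|^2 = 2 - 2\operatorname{Re}\langle V^*\rho(g_v)V\zeta, \zeta'\rangle \le 8\eps.
\]
The left-hand side is also equal to $\|\rho(g_v^{-1})V\zeta' - V\zeta\|^2$. By induction on the word length,
\[
\|\rho(g)V\xi - V\pi(g)\xi\| \le |g|\sqrt{8\eps} \quad \text{for } |g| \le R.
\]
So if $x \in \CC\Gamma$ is supported on elements of length at most $R$ then
\[
\|\pi(x)\xi\| \le \|\rho(x)\| + R\sqrt{8\eps}\,\|x\|_{\ell^1}.
\]
As $\pi$, $\xi$, $R$ and $\eps$ were arbitrary, Proposition \ref{rfd} follows. \qed


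\section{The lifting property} \label{sec:lifting}

\subsection{Nomenclature}

A separable unital $C^*$-algebra $A$ has LP if, for every unital $C^*$-algebra $B$ and closed two-sided ideal $I$, every ucp map $A \to B/I$ lifts to a ucp map $A \to B$. We will use three classical results.
\begin{enumerate}
\item \label{free} The full $C^*$-algebra of a countable free group has LP (\cite{Kir94}; see also \cite[Theorem 13.1.3]{BO}).

\item \label{closed} For separable $A$, the liftable ucp maps $A \to B/I$ form a closed set for pointwise norm convergence \cite[Theorem 6]{Arveson}.

\item \label{quasicentral} The ideal $I$ has an approximate unit $(e_\lambda)$ with $0 \le e_\lambda \le 1$ and $\|[e_\lambda, x]\| \to 0$ for all $x \in B$ \cite[Theorem 1]{Arveson}.
\end{enumerate}

\begin{lem} \label{factor}
  Let $\Delta$ be a countable group with generating set $Y$. Suppose that for every finite $Y_0 \subseteq Y$ and every $\eps > 0$ there are an algebra $D$ with LP and ucp maps $\psi : C^*(\Delta) \to D$, $\chi : D \to C^*(\Delta)$ such that $\|\chi\psi(g) - g\| \le \eps$ for $g \in Y_0$. Then $\Delta$ has LP.
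\end{lem}

\begin{proof}
  Represent $C^*(\Delta)$ faithfully and write $\chi\psi = V^*\rho(\cdot)V$ by Stinespring's theorem. By \eqref{intertwine}, $\|\rho(g)V - Vg\| \le \ell\sqrt{2\eps}$ for every word $g$ of length $\ell$ in $Y_0^{\pm 1}$. So the identity of $C^*(\Delta)$ is a pointwise limit of maps $\chi\psi$. If $\varphi : C^*(\Delta) \to B/I$ is ucp then $\varphi\chi$ lifts, hence so does $\varphi\chi\psi$. By \eqref{closed}, $\varphi$ lifts as well.
\end{proof}


\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

\begin{prop} \label{lp}
  If $L$ has no squares then $\Gamma_{L,m}$ has LP.
\end{prop}

\begin{proof}
  Let $B$ be the full $C^*$-algebra of the free group on $S$. Let $q : B \to C^*(\Gamma)$ be the quotient map and $I$ its kernel. Fix $0 < \eps < 1$ and use the notation of \ref{encoding}. Lift each $f_{v,i}(g_v)$ to an element $a_{v,i} \in B$ with $0 \le a_{v,i} \le 1 - \eps$. The commutators of this family along the edges of $L'$ lie in $I$.

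  Take $h = 1 - e_\lambda$, with $e_\lambda$ as in \eqref{quasicentral}. For large $\lambda$ the hypotheses of Lemma \ref{slow} hold with $\eta = \delta/5$. So Lemma \ref{representation} applies to $b_{v,i} = ha_{v,i}h$, and gives a ucp map
  \[
  \psi = V^*\rho(\cdot)V : C^*(\Gamma) \to B
  \]
  with $\|\psi(g_v) - F_v(b)\| \le \eps$. Since $q(b_{v,i}) = f_{v,i}(g_v)$, it follows from \eqref{decode} that $\|q\psi(g_v) - g_v\| \le 4\eps$. We conclude by \eqref{free} and Lemma \ref{factor}.
\end{proof}

If $L$ has an induced square then $W_L$ contains $\ZZ^2$ and is not hyperbolic. So Theorem \ref{main1} follows from Propositions \ref{rfd} and \ref{lp}, as do the positive statements in Theorem \ref{main2}.

For the remaining implication, if $L$ has an induced square then $A_L$ contains $\FF_2 \times \FF_2$. This group is not RFD, as recalled in the introduction. By Lemma \ref{permanence} below, neither is $A_L$. \qed


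\subsection{Related groups}

The following is well known, and we include the short proof.

\begin{lem} \label{permanence}
  Let $\Delta_0 \le \Delta$ be countable groups. If $\Delta$ is RFD (resp.\ has LP) then the same holds for $\Delta_0$. The converse is true if $\Delta_0$ has finite index.
\end{lem}

\begin{proof}
  Both properties pass from a $C^*$-algebra to a unital subalgebra onto which there is a ucp retraction. The subalgebra $C^*(\Delta_0) \subseteq C^*(\Delta)$ is of this kind \cite[Section 2.5]{BO}.

  If $\Delta = \bigsqcup_{i=1}^r s_i\Delta_0$, induction defines a homomorphism $\iota : C^*(\Delta) \to M_r(C^*(\Delta_0))$. Here $\iota(g)_{ij}$ is $s_i^{-1}gs_j$ if this lies in $\Delta_0$, and $0$ otherwise. The ucp map $X \mapsto \frac1r\sum_{i,j} s_iX_{ij}s_j^{-1}$ is a left inverse to $\iota$.
\end{proof}

The graph product over $L$ of groups $\Delta_v$, $v \in S$, is the quotient of their free product in which $\Delta_u$ and $\Delta_v$ commute whenever $u \sim v$.

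\begin{prop} \label{amenable}
  If $L$ has no squares then every graph product $\Delta$ of countable amenable groups over $L$ has LP.
\end{prop}

\begin{proof}
  Two graph products of finite groups over $L$ are commensurable if their vertex groups have the same orders \cite{JS01}. So the case of finite vertex groups follows from Proposition \ref{lp} and Lemma \ref{permanence}, after deleting the vertices with trivial group.

  In general each $C^*(\Delta_v)$ is nuclear, and every matrix algebra is a direct summand of the algebra of a finite group. So there are finite groups $Q_v$ and ucp maps $C^*(\Delta_v) \to C^*(Q_v) \to C^*(\Delta_v)$ whose composition is as close as we like to the identity on a given finite subset of $\Delta_v$. Let $Q$ be the graph product of the $Q_v$ over $L$.

  By Atkinson's theorem \cite{Atkinson}, ucp maps from the vertex algebras to a unital $C^*$-algebra whose ranges commute along the edges have a common ucp extension to the full graph product. We thus obtain ucp maps $C^*(\Delta) \to C^*(Q) \to C^*(\Delta)$ extending the previous ones. Lemma \ref{factor} applies with $Y = \bigcup_v \Delta_v$.
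\end{proof}


\end{document}
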